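\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sc}{R}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title{Scalar Curvature Blow-up at Every Singular Point of a Four-Dimensional Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Buzano and Di Matteo proved that the scalar curvature of a Ricci flow blows up at a Type~I rate at each Type~I singular point. We remove the Type~I hypothesis in dimension four. At every singular point $p$ of a non-collapsed four-dimensional flow, and in particular of a closed one, we have $\liminf_{t\nearrow T}(T-t)\Sc(p,t)\geq c>0$, where $c$ depends only on an entropy bound. The main step is to show that a non-trivial flat cone $\R^4/\Gamma$ is never a tangent flow at the first singular time. The proof uses Bamler's compactness theory and a recent inequality of OpenAI for trees of Ricci-flat spaces.
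\end{abstract}

\section{Introduction and Main Results}

\subsection{Singular Points in Dimension Four}

All Ricci flows $(M,g(t))$ below are connected and complete, with bounded curvature on compact time intervals. We assume that they are non-collapsed, in the sense that the pointed Nash entropy satisfies
\begin{equation}\label{eq.entropy}
\mathcal N_{x,t}(\tau)\geq -Y
\end{equation}
whenever it is defined. On a closed manifold and a finite interval $[0,T)$ this always holds, with $Y$ depending on $g(0)$ and $T$, by Perelman's monotonicity formula \cite{Per}.

For a flow on $[0,T)$ with $T<\infty$, a point $p$ is \emph{singular} if the curvature is unbounded on $U\times[0,T)$ for every neighbourhood $U$ of $p$. We write $\Sigma$ for the set of such points. Following \cite{BDM1}, a singular point is of \emph{Type~I} if its parabolic curvature scale at time $t$ stays above a positive multiple of $\sqrt{T-t}$, and of \emph{Type~II} otherwise. Buzano and Di Matteo \cite[Theorem 1.1]{BDM2} showed, in all dimensions, that $\liminf_{t\nearrow T}(T-t)\Sc(p,t)>0$ at Type~I points. In dimension four we obtain this at all singular points, with a uniform constant.

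\begin{theorem}[Scalar Curvature Blow-up at All Singular Points]\label{mainthm}
For every $Y<\infty$ there is $c(Y)>0$ with the following property. If $(M^4,g(t))_{t\in[0,T)}$, $T<\infty$, is a Ricci flow satisfying \eqref{eq.entropy}, then
\[
\liminf_{t\nearrow T}\,(T-t)\Sc(p,t)\geq c(Y)\qquad\text{for every }p\in\Sigma.
\]
\end{theorem}

Let us compare this with earlier work. Under a global Type~I bound, scalar curvature blow-up at singular points is due to Enders, M\"uller and Topping \cite{EMT}; see also \cite{MM}. Such a bound is now known on compact K\"ahler surfaces \cite{CCHZ}, but general four-dimensional flows can have Type~II singularities, even ones modelled on a Ricci-flat space \cite{App}. Flows with bounded scalar curvature were studied by Bamler and Zhang \cite{BZ} and by Simon \cite{Sim}. Recently, OpenAI \cite{OAI2} proved that a closed four-dimensional flow with bounded scalar curvature extends smoothly, so that $\limsup_{t\nearrow T}\max_M\Sc=\infty$ at a singular time. Theorem~\ref{mainthm} adds a rate to this, and does so at every singular point and along every sequence of times.

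The round sphere shows that the rate is optimal. Some restriction on the dimension is necessary, since in high dimensions there are closed flows that become singular with bounded scalar curvature \cite{OAI1}. We make no claim about the intermediate dimensions or about collapsed non-compact flows.

\begin{corollary}[Volume and Integral Estimates]\label{maincor}
Let $(M^4,g(t))_{t\in[0,T)}$ be a closed Ricci flow that becomes singular at $T<\infty$.
\begin{enumerate}[i)]
\item We have $\Sigma=\{p\mid\int_0^T\Sc(p,t)\,dt=\infty\}$, and $\Vol_{g(t)}(\Sigma)\to0$ as $t\nearrow T$.
\item There is $c(Y)>0$ such that $\Vol_{g(t)}\{\Sc\geq c/(T-t)\}\geq c(T-t)^2$ for all $t$ close to $T$. In particular $\int_0^T\!\int_M|\Sc|^3=\infty$, and $\int_M|\Sc|^q\to\infty$ for every $q>2$.
\end{enumerate}
\end{corollary}

\subsection{Flat Tangent Cones}

By Bamler \cite{Bam3}, a tangent flow at the first singular time of a four-dimensional flow is either an orbifold shrinker with $\Sc>0$ or a flat cone $\R^4/\Gamma$. We exclude the non-trivial flat cones.

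\begin{theorem}[No Flat Tangent Cones]\label{conethm}
In the setting of Theorem~\ref{mainthm}, every tangent flow at time $T$ is either Euclidean space or has positive scalar curvature.
\end{theorem}

A smooth flow close to $\R^4/\Gamma$ contains a small bubble at the vertex. We show that the size of this bubble can change only by a fixed factor, even over times much longer than its own time scale (Theorem~\ref{thm.size}). It therefore cannot stay below $\sqrt{T-t}$.

An essential input is the tree inequality from the preprint \cite{OAI3}, which we quote as Theorem~\ref{thm.tree} and use once. It concerns a renormalised Einstein--Hilbert functional, studied earlier by Deruelle and Ozuch \cite{DO}. The scheme for applying it is that of \cite{OAI2}: attach an asymptotically locally Euclidean (ALE) end to a collar around the bubble, and compare the variation of the functional with the $L^2$ norm of the Ricci tensor. The use of the Bianchi identity on necks, of a maximal function in time, and of filled-in annuli also comes from there.

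In \cite{OAI2}, the scalar curvature bound makes every blow-up limit Ricci-flat and controls distances and curvature energy. None of this is available to us. Instead, we show that a bubble is almost Ricci-flat if the neck around it lasts long enough (Lemma~\ref{lemma.ricciflat}). We control smaller bubbles by induction on $|\Gamma|$, and we rule out bubbles that change on their own time scale by a descent argument.

Section~\ref{sec.background} collects the results that we quote. Sections~\ref{sec.necks} and~\ref{sec.ends} treat necks and ALE ends. We prove Theorem~\ref{thm.size} in Section~\ref{sec.size} and the results above in Section~\ref{sec.proofs}.

\section{Bamler's Theory and the Tree Inequality}\label{sec.background}

From now on, flows are four-dimensional and satisfy \eqref{eq.entropy}, and constants may depend on $Y$. We write $\Box=\partial_t-\Delta$ and $g_E$ for the Euclidean metric. The group $\Gamma\subset O(4)$ is always finite and acts freely on $S^3$. On a region with local length scale $r$ we set $|S|_k=\sum_{j\leq k}r^j|\nabla^jS|$. A flow that starts at time $t_0$ satisfies $\Sc\geq-2/(t-t_0)$.

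We denote conjugate heat kernel measures by $\nu_{x,t;s}$. Their variance is at most $C(t-s)$, and their density is at most $C(t-s)^{-2}$ when $\Sc\geq-(t-s)^{-1}$; see \cite[Section 3 and Theorem 7.1]{Bam1}. A conjugate heat kernel $\mu=(\mu_s)$ \emph{based at the singular time} is a limit of these whose base times tend to $T$. Tangent flows are the blow-up limits of the pairs $(g,\mu)$; see \cite[Section 2.6]{Bam3} and \cite[Lemma 3.1]{BDM2}.

\begin{theorem}[Bamler {\cite[Theorems 2.16, 2.18 and Section 2.10]{Bam3}}]\label{thm.bamler}
Consider flows $g_i$ on intervals from $-T_i$ to $0$, where $T_i\to\infty$, with conjugate heat kernels $\mu^i$ based at time $0$.
\begin{enumerate}[i)]
\item If $\mu^i=\nu_{x_i,0}$ and $\limsup\Sc(x_i,0)\leq0$, then a subsequence $\mathbb F$-converges to the static flow on a complete Ricci-flat orbifold with isolated singularities.
\item If the Nash entropies of $\mu^i$ converge to a constant function, then a subsequence $\mathbb F$-converges to a gradient shrinker on an orbifold with isolated singularities. Either $\Sc>0$, or the limit is $\R^4/\Gamma$ with the Gaussian measure centred at the vertex.
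\end{enumerate}
In both cases the metrics and densities converge smoothly, for negative times, away from the orbifold points, which have non-trivial groups and zero measure.
\end{theorem}

In i), Bamler's hypothesis $\iint|\Ric|^2d\mu^i_sds\to0$ on bounded intervals follows from $\Box\Sc=2|\Ric|^2$ and $\Sc\geq-o(1)$. For non-compact flows see the appendix of \cite{Bam4}. We use two standard supplements. First, if the limit is static, then by pseudolocality \cite[Theorem 10.3]{Per} the smooth convergence is uniform up to time $0$. It also holds up to any positive times tending to $0$ for which the flows exist. Second, regions of bounded curvature are non-collapsed, so they cannot approach an orbifold point. Hence a connected region of bounded size and bounded curvature converges into the regular part, provided that it contains the base point or carries a definite amount of $\mu^i$.

For a metric $g$ with one ALE end of order greater than one, set
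\[
E(g)=\lim_{s\to\infty}\Big(\int_{|y|<s}\Sc\,dV-\int_{|y|=s}(\partial_jg_{ij}-\partial_ig_{jj})\,n_i\,dS\Big),
\]
where the first integral includes the compact part. By \cite[Lemma 2.1]{OAI3}, $E$ scales like a squared length and is invariant under isotopies with displacement $O(|y|^{-1/2})$. For variations decaying like $|y|^{-3/2}$, it satisfies
\begin{equation}\label{eq.variation}
DE_g(h)=\int\big\langle\tfrac12\Sc g-\Ric,h\big\rangle\,dV.
\end{equation}

Now fix a finite rooted tree of Ricci-flat four-manifolds $V_v$. Each is compact apart from one exterior end and one puncture for each child. The two ends of an edge are modelled on the same $\R^4/\Gamma$ with $\Gamma\neq1$. Let $g_i$ be metrics on the manifold obtained by joining the $V_v$ at scales $a_v=a_{v,i}$. We assume that $a_{\rm root}=1$, that $a_c/a_p\to0$ for each edge from a parent $p$ to a child $c$, and that $a_v^{-2}g_i$ converges to $V_v$ on compact subsets. Each edge carries coordinates $y$ on $\{Ca_c\leq|y|\leq a_p/C\}/\Gamma$ which rescale to the end coordinates of its two vertices. Put $w=(a_c/|y|)^{1/2}+(|y|/a_p)^{1/2}$ on an edge, and $w=|y|^{-3/2}$ on the exterior end of the root.

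\begin{theorem}[Tree inequality {\cite[Theorem 2.2]{OAI3}}]\label{thm.tree}
Let $m_i\to0$. Suppose that $|g_i-g_E|_{20}\leq Cw$ and $|y|^2|\Ric|_{10}\leq Cm_iw$ on the edges and on the exterior end of the root. Suppose also that $a_v^2|\Ric|_{10}\leq Cm_i$ on the remaining compact part of each vertex. Then $E(g_i)=o(m_i)$.
\end{theorem}

Finally, let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R$. For a bounded function $e\geq0$, set $e^*=(\mathcal M e^{3/4})^{2/3}$. Then $e^*\geq\mathcal M\sqrt e$ and $\int(e^*)^2\leq C\int e$. By Coifman and Rochberg \cite{CR}, $\mathcal Me^*\leq C_1e^*$ for a universal $C_1\geq1$. We call a bounded function $F>0$ a \emph{weight} if $\mathcal MF\leq C_1F$. Positive constants are weights, and so are their sums with functions $e^*$.

\section{Conical Necks}\label{sec.necks}

\begin{definition}[Conical Points]
A point $(x,t)$ is \emph{$\delta$-conical}, with radius $s$ and group $\Gamma\neq1$, if the flow is defined on $[t-\delta^{-2}s^2,t]$ and the following holds. There is an embedding $\phi$ of $\{\delta<|y|<\delta^{-1}\}/\Gamma$ with $x\in\phi(\{|y|=1\})$ and $|s^{-2}\phi^*g-g_E|_{[1/\delta]}\leq\delta$ on that time interval.
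\end{definition}

By non-collapsing, only finitely many groups occur up to conjugacy. A flat annulus with $\Gamma\neq1$ has non-trivial holonomy, and any isometric embedding of it into a flat cone preserves $|y|$. By compactness, the curvature scale at a conical point is therefore comparable to its radius, and the functions $s|y|$ of overlapping annuli are arbitrarily close for small $\delta$. By pseudolocality, this also holds for annuli whose times differ by at most $s^2$.

We can thus fix a small $\bar\delta$ and use a partition of unity to obtain a smooth function $r$ near the set of $\bar\delta$-conical points. Around each of these points, $r$ is $10^{-3}$-close to $s|y|$ in the scale-invariant space-time $C^2$ norm. We rescale $r$ together with the flow.

\begin{definition}[Necks and Inner Radius]
Let $\delta\ll\bar\delta$. A \emph{$\delta$-neck} over $[a,b]\times J$ is a set of $\delta$-conical points on which $(r,t)$ is a fibration over $[a,b]\times J$ with fibre $S^3/\Gamma$. Its \emph{inner radius} $\lambda(t)$ is the infimum of all $a'$ such that its slice at time $t$ extends to a $\delta$-neck over $[a',b]\times\{t\}$.
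\end{definition}

For a given smooth flow, $\lambda$ has a positive lower bound on each compact time interval.

\begin{lemma}[Coordinates on necks]\label{lemma.chart}
For small $\delta$, a time slice of a $\delta$-neck has coordinates $y$ with $|y|/r\in[0.99,1.01]$ and
\[
|g-g_E|_{40}\leq C\omega(|y|),\qquad\text{where }\ \omega(s)=\sup_{s/8\leq r\leq8s}r^2|\Rm|_{50}.
\]
\end{lemma}

\begin{proof}
This is a standard patching argument; compare \cite{BKN}. Rescale a dyadic annulus to unit size and pass to its simply connected cover. Radial gauges on balls patch to an orthonormal coframe that is parallel up to $O(\omega)$. Integrating it gives a map $y$ to $\R^4$ which is isometric up to $O(\omega)$. The deck group acts on $y$ by rigid motions up to $O(\omega)$. Averaging over the group corrects these motions to an action, which is conjugate to the given one, and makes $y$ equivariant.

The transition map between consecutive annuli is then within $O(\omega)$ of an orthogonal map normalising $\Gamma$. We remove these orthogonal maps one after the other and interpolate on the overlaps.
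\end{proof}

The decay estimates on necks rest on the following Liouville theorem.

\begin{lemma}\label{lemma.liouville}
Let $\psi$ be a smooth $\Gamma$-invariant tensor field on $(\R^4\setminus0)\times(-\infty,0]$, with $\Gamma\neq1$.
\begin{enumerate}[i)]
\item If $\psi$ is a closed tensor-valued two-form with $\Box\psi=0$ and $|\psi|\leq C(|y|^{-5/2}+|y|^{-3/2})$, then $\psi=0$.
\item Let $\psi$ be a divergence-free symmetric two-tensor with $\Box\partial\psi=0$. Suppose that $|\psi|\leq\theta(t)(|y|^{-7/2}+|y|^{1/2})$, where $\int_{-h}^0\theta\leq Ch$ for all $h$. Then $\partial\psi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\psi$ is locally integrable across $y=0$. Cutting test functions off near $y=0$ shows which terms can appear there in the distributional equations. Let $\mathfrak d$ be the Dirac mass at $0\in\R^4$.

In i) we get $d\psi=0$ and $\Box\psi=A(t)\mathfrak d$. Thus $dy^j\wedge A=0$ for all $j$, so $A=0$. The mean value inequality on large cylinders gives $\psi=0$.

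In ii) we get
\[
\Box\psi_{ij}=c_{ij}(t)+A_{ij}(t)\mathfrak d+B_{ijk}(t)\partial_k\mathfrak d,\qquad \partial_j\psi_{ij}=v_i(t)\mathfrak d.
\]
The vector $v$ is $\Gamma$-invariant, so it vanishes. Taking the divergence of the first equation gives $A=0$ and $B_{ijk}=-B_{ikj}$. Since also $B_{ijk}=B_{jik}$, we have $B=0$. Hence $\partial\psi$ solves the heat equation on all of $\R^4$. The mean value formula on a cylinder of large radius $\rho$, with one integration by parts, gives $|\partial\psi|\leq C\rho^{-1/2}$ at any fixed point.
\end{proof}

\begin{lemma}[Decay on necks]\label{lemma.decay}
The following holds for all sufficiently small $\delta$. On a $\delta$-neck over $[a,b]\times[t_0,t_1]$, set $d=\min\{b,\sqrt{t-t_0}\}$ and $w=(a/r)^{1/2}+(r/d)^{1/2}$.
\begin{enumerate}[i)]
\item We have $r^2|\Rm|_k\leq C_k\delta w$.
\item Let $F,G$ be weights. Suppose that $r^2|\Ric|_1$ is at most $G(t)$ on the whole neck, and at most $F(t)$ where $r\leq2a$. Then for $2a\leq r\leq d/2$,
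\[
|\Ric|\leq C\big(Fa^{3/2}r^{-7/2}+Gd^{-2}\big),\qquad r|\nabla\Ric|_k\leq C_k\big(Fa^{3/2}r^{-7/2}+Gd^{-2}w\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Interior estimates for linear parabolic systems bound all derivatives of a solution by its $L^1$ norm on a backward cylinder. We apply them to
\[
\Box\Rm=\Rm*\Rm,\qquad\Box\Ric=\Rm*\Ric,\qquad\Box\nabla\Ric=\Rm*\nabla\Ric+\nabla\Rm*\Ric.
\]

i) It suffices to treat $k=0$. If the claim fails, there are necks with $\delta\to0$ and $\sup r^2|\Rm|/(\delta w)\to\infty$. Pick points where half of the supremum is attained. Since $r^2|\Rm|\leq C\delta$, we have $a/r\to0$ and $d/r\to\infty$ at these points. Rescale and translate so that they have $r=1$ and $t=0$, and divide $\Rm$ by its norm there. By the second Bianchi identity, a subsequence converges to a non-zero tensor as in Lemma~\ref{lemma.liouville}~i). This is a contradiction.

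ii) Put $W=Fa^{3/2}r^{-7/2}+Gd^{-2}w$ and $\Theta=\sup_{r\leq d}r|\nabla\Ric|/W$. The quotient is at most $(d/r)^{5/2}$, so $\Theta$ is finite. Integrating inwards from $r=d$ gives
\begin{equation}\label{eq.inward}
|\Ric|\leq C(1+\Theta)\big(Fa^{3/2}r^{-7/2}+Gd^{-2}\big),\qquad\text{so}\qquad w|\Ric|\leq C(1+\Theta)W.
\end{equation}
It is therefore enough to bound $\Theta$. The higher derivatives then follow from the weight property and the interior estimates for the pair $(r\nabla\Ric,w\Ric)$, with the factors $r$ and $w$ frozen. By i), this pair solves a system with bounded coefficients.

Suppose that $\delta\to0$ and $\Theta\to\infty$, and normalise at almost maximal points as before. Again $d/r\to\infty$ there. Divide $\nabla\Ric$ by the value of $\Theta W$ at these points. Since $F$ and $G$ are weights, the result is locally bounded in $L^1$. By the interior estimates, it subconverges smoothly to a tensor $\Psi\neq0$ with
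\[
|\Psi|\leq\theta(t)\big(|y|^{-9/2}+|y|^{-1/2}\big),\qquad\int_{-h}^0\theta\leq Ch.
\]
By i) and \eqref{eq.inward}, all terms containing $\Rm$ or $\nabla\Rm$ vanish in the limit. Hence $\Box\Psi=0$ and $\Psi$ is curl-free. If $a/r$ has a positive limit, then $\Psi$ vanishes on a collar of the inner boundary, by the hypothesis on $r\leq2a$. In that case we extend $\Psi$ by zero.

Write $\Psi=\partial\psi$, where $\psi$ has mean zero on the unit sphere. By the contracted Bianchi identity, Lemma~\ref{lemma.liouville}~ii) applies to $\psi-\frac12(\tr\psi)g_E$. It gives $\Psi=0$, a contradiction.
\end{proof}

We now fix $\delta$, small enough for these lemmas to apply to $2\delta$-necks, and small in terms of the constants in the next proof and in Section~\ref{sec.ends}. A \emph{neck} will mean a $\delta$-neck.

The next lemma assumes nothing about the region enclosed by the neck. The idea is that Ricci curvature near the inner boundary produces scalar curvature of order $r^{-2}$ along the neck, while Lemma~\ref{lemma.decay} allows only $r^{-7/2}$.

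\begin{lemma}[Long necks are almost Ricci-flat]\label{lemma.ricciflat}
On a neck over $[1,b]\times[-b^2,b^2]$ we have $|\Ric|\leq Cb^{-1/32}$ on $\{4\leq r\leq8\}$ at time $0$.
\end{lemma}

\begin{proof}
We may assume that $b$ is large, and we put $\rho=b^{1/4}$. The function $S=\Sc+b^{-2}$ is non-negative on the neck. Lemma~\ref{lemma.decay} with $F=G=C\delta$ gives
\begin{equation}\label{eq.firstR}
|\Sc|\leq C\delta(r^{-7/2}+b^{-2})\leq r^{-3}\qquad\text{for }2\leq r\leq2\rho,\ |t|\leq b^2/2.
\end{equation}
Let $\varphi=(1-2/r)_+^4$. Since $(\partial_t+\Delta)(1-2/r)\geq r^{-3}$, we have $(\partial_t+\Delta-\Sc)\varphi\geq0$ in this region. Set $e(t)=\int_{r\leq9}|\Ric|^2\varphi\,dV$.

Let $I\subset[-b^2/3,b^2/3]$ be an interval of length $\rho^2$. We test $\Box S=2|\Ric|^2$ against $\varphi$ times a space-time cut-off at scale $\rho$. This gives
\begin{equation}\label{eq.test}
\int_Ie\,dt\leq C\rho^{-2}\int_{3I}\int_{r\leq2\rho}S\varphi\,dV\,dt.
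\end{equation}
By \eqref{eq.firstR}, the right-hand side is at most $C\rho^{1/2}$.

Let $F=(e\,1_{\{|t|\leq b^2/4\}})^*+\rho^{-1}$. The function in brackets has average at most $C\rho^{-3/2}$ on each interval of length at least $\rho^2$. Splitting it into its parts inside and outside $9I$, we find $\rho^{-2}\int_{3I}F^2\leq C\rho^{-3/2}$.

By the interior estimates, $|\Ric|_1\leq CF$ for $4\leq r\leq8$ and $|t|\leq b^2/5$. Lemma~\ref{lemma.decay} with $a=4$ now gives $S\leq C(Fr^{-7/2}+b^{-2})$ for $8\leq r\leq2\rho$ and $|t|\leq b^2/6$. Moreover, $\int_{r\leq9}S\varphi\leq CF$ by Cauchy--Schwarz. Inserting these bounds in \eqref{eq.test} for $I=[-\rho^2,0]$ yields
\[
\int_Ie\,dt\leq C\rho^{1/2}\rho^{-3/4}+C\rho^4b^{-2}\leq C\rho^{-1/4}.
\]
The interior estimates finish the proof.
\end{proof}

\begin{lemma}[Static limits]\label{lemma.static}
There are $\eps_1>0$ and $D\geq2$ with the following property. Consider flows with necks at time $0$ whose outer radii tend to infinity and whose inner radii tend to $\lambda_\infty<\infty$. Suppose that the flows, based on the necks, converge to a static orbifold $V$ as in Theorem~\ref{thm.bamler}~i). Then $V$ is ALE with a single end modelled on $\R^4/\Gamma$, and
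\begin{equation}\label{eq.upper}
r^2|\Rm|\leq\eps_1/2\qquad\text{for }r>D\lambda_\infty.
\end{equation}
If $\lambda_\infty>0$, then all orbifold groups of $V$ have order less than $|\Gamma|$, and
\begin{equation}\label{eq.lower}
\max_{4\lambda_\infty\leq r\leq8\lambda_\infty}r^2|\Rm|\geq\eps_1.
\end{equation}
\end{lemma}

\begin{proof}
The limit contains a static $2\delta$-neck over $(\lambda_\infty,\infty)$. Lemma~\ref{lemma.decay}~i), whose proof is local, gives $r^2|\Rm|\leq C(\lambda_\infty/r)^{1/2}$ on it. So the neck is an ALE end, and the splitting theorem \cite{BoZ} excludes other ends.

Let $\lambda_\infty>0$. If $V$ were flat on an open set, it would be flat by analyticity, and hence equal to $\R^4/\Gamma$. All points with $\lambda_\infty/2\leq r\leq2\lambda_\infty$ would then be $\delta$-conical far along the sequence. This contradicts the definition of the inner radius.

It follows that \eqref{eq.lower} holds with a uniform $\eps_1$. Indeed, otherwise Theorem~\ref{thm.bamler}~i), applied to a diagonal sequence with inner radius $1$, would produce a limit that is flat on an open set. We then choose $D$ so that \eqref{eq.upper} holds. The bound on the orbifold groups follows from the Bishop--Gromov inequality, which is strict because $V$ is not a cone.
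\end{proof}

\section{Attaching an ALE End}\label{sec.ends}

We show that the outer part of a neck can be replaced by an almost Ricci-flat ALE end, and that the choice of this end affects $E$ only to second order. We work with $\Gamma$-invariant tensors on $\R^4$, where $\Gamma\neq1$. In this section, $r=\max\{1,|y|\}$, the operator $\Delta^{-1}$ is the Euclidean Newtonian potential, and $|\cdot|_{k,\alpha}$ is the scale-invariant local H\"older norm. The constant $\delta_1>0$ is sufficiently small, and $\delta\ll\delta_1$.

We use the following form of the Schauder estimates. If $\omega(r)>0$ satisfies $C^{-1}s^{-7/2}\leq\omega(sr)/\omega(r)\leq Cs^{-1/2}$ for $s\geq1$, then
\begin{equation}\label{eq.schauder}
|f|_{k,\alpha}\leq\omega\quad\Longrightarrow\quad|\partial^2\Delta^{-1}f|_{k,\alpha}\leq C\omega.
\end{equation}
This follows by splitting $f$ into dyadic pieces.

\begin{lemma}[Existence of ends]\label{lemma.exist}
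Let $\rho\geq100$, $0<m\leq\delta_1\rho^{-2}$ and $w=r^{-1/2}+(r/\rho)^{1/2}$. Let $g=g_E+h$ be a metric on $\{1/4\leq|y|\leq\rho\}$ with
\[
|h|_{40}\leq\delta_1w,\qquad|\Ric|\leq m,\qquad r|\nabla\Ric|_{35}\leq mw,
\]
and with $|h|_{40}\leq m\rho^2$ for $|y|\geq\rho/2$. Then the restriction of $g$ to $\{1/2\leq|y|\leq6\}$ extends to a metric $\tilde g$ on $\{|y|\geq1/2\}$ with the following property. In coordinates $\tilde y$ with $|\tilde y-y|\leq C\delta_1|y|$, we have
\begin{equation}\label{eq.end}
|\tilde g-g_E|_{25}\leq C\delta_1|\tilde y|^{-3/2},\qquad|\Ric_{\tilde g}|_{23}\leq Cm|\tilde y|^{-7/2}\qquad\text{for }|\tilde y|\geq1.
\end{equation}
\end{lemma}

\begin{proof}
Cut $h$ off in $|y|\leq1/2$ and in $|y|\geq\rho/2$ to get a metric $g_0$ on $\R^4$. We will correct $g_0$ by a tensor of size $O(mr^2)$.

Let $\|S\|$ be the least constant for which
\[
|S|\leq\|S\|,\quad r|\partial S|_{30,\alpha}\leq\|S\|w\quad(r\leq\rho),\qquad|S|_{31,\alpha}\leq\|S\|(\rho/r)^{7/2}\quad(r\geq\rho).
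\]
For a symmetric two-tensor $S$, put $u=\Delta^{-1}S$. For $r\geq\rho$ we have $|u|_{33,\alpha}\leq C\|S\|\rho^2(\rho/r)^{3/2}$. For $r\leq\rho$, \eqref{eq.schauder} applied to $\partial S$ gives $r|\partial^3u|_{30,\alpha}\leq C\|S\|w$. Since $\int_1^\rho w\,dr/r\leq4$, integrating inwards yields $\|\partial^2u\|\leq C\|S\|$.

The first-order Taylor polynomial of $u$ at $0$ equals $\mathcal L_Xg_E$ for an equivariant vector field $X$ of degree at most two, which depends linearly on $S$. Let $\zeta$ be a cut-off equal to $1$ for $r\leq\rho$ and to $0$ for $r\geq2\rho$, and set
\[
P(S)=u-\mathcal L_{\zeta X}g_E.
\]
Then $P(S)$ vanishes to second order at $0$, and
\begin{equation}\label{eq.P}
|P(S)|_{33,\alpha}\leq C\|S\|\min\{r^2,\rho^2(\rho/r)^{3/2}\}.
\end{equation}
The linearised Ricci operator at $g_E$ annihilates Lie derivatives. With $Z=\operatorname{div}u-\frac12\nabla\tr u$, we therefore have
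\[
\Ric(g_0+P(S))=\Ric(g_0)-\tfrac12S+\tfrac12\mathcal L_Zg_E+Q(S).
\]
Each term of $Q$ contains a factor of $P(S)$ and a further factor of $g_0-g_E$ or $P(S)$, with two derivatives in total. Note that $mr^2\leq\delta_1w$ for $r\leq\rho$. By \eqref{eq.P}, the map $Q$ is thus $C\delta_1$-Lipschitz for $\|\cdot\|$ on a ball of radius $Cm$.

Let $\xi$ be a cut-off equal to $0$ for $|y|\leq1$ and to $1$ for $|y|\geq2$. By assumption $\|\xi\Ric(g_0)\|\leq Cm$. The contraction principle gives a solution of $S=2\xi(\Ric(g_0)+Q(S))$ with $\|S\|\leq Cm$. The metric $g_1=g_0+P(S)$ then satisfies
\[
\Ric(g_1)=\tfrac12\mathcal L_Zg_E\qquad\text{for }r\geq2.
\]

Next we estimate $Z$. By invariance $Z(0)=0$, so $|Z|_{30,\alpha}\leq Cm$ for $r\leq3$. For $r\geq2$, the Bianchi identity of $g_1$ expresses $\Delta Z$ linearly in $\partial^2Z$ and $r^{-1}\partial Z$, with coefficients of size $O(\delta_1)$. The quantity $N=\sup r^{5/2}|Z|_{30,\alpha}$ is finite, and $\int\Delta Z=0$. Hence
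\[
N\leq C\sup r^{9/2}|\Delta Z|_{28,\alpha}\leq Cm+C\delta_1N,
\]
and so $N\leq Cm$. By \eqref{eq.P}, the metric $\tilde g=g_0+\xi(y/6)P(S)$ has the required Ricci bound.

It remains to find the coordinates. Extend $w$ by $(\rho/r)^{3/2}$ for $r\geq\rho$, so that $|\tilde g-g_E|_{32}\leq C\delta_1w$. By \eqref{eq.schauder} and the contraction principle, there is an equivariant solution of $\Delta_{\tilde g}(y+z)=0$ on $\R^4$ with $r|\partial^2z|_{30,\alpha}\leq C\delta_1w$ and $z\to0$ at infinity. Then $|\partial z|\leq C\delta_1$ and $z(0)=0$, so $\tilde y=y+z$ is a chart. In this chart, $\tilde h=\tilde g-g_E$ is $O(\delta_1)$ in scale-invariant norms, decays like $r^{-3/2}$, and solves
\begin{equation}\label{eq.reduced}
\tilde g^{ab}\partial_a\partial_b\tilde h+\partial\tilde h*\partial\tilde h=-2\Ric_{\tilde g}.
\end{equation}
The right-hand side is $O(\delta_1r^{-7/2})$. Inverting $\Delta$ and absorbing the nonlinear terms gives \eqref{eq.end}.
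\end{proof}

\begin{lemma}[Comparison of ends]\label{lemma.unique}
Let $g_1,g_2$ be complete ALE metrics whose ends satisfy \eqref{eq.end}. Suppose that the compact part of $g_1$ bounded by $\{|\tilde y|=3\}$ is isometric to a part of $g_2$, by a map that changes $|\tilde y|$ by less than $1/10$. Then $|E(g_1)-E(g_2)|\leq Cm^2$.
\end{lemma}

\begin{proof}
In the two charts, the isometry is within $C\delta_1$ of an orthogonal map. After rotating and interpolating the second chart, we may assume that it is the identity. The difference $E(g_1)-E(g_2)$ does not depend on the common interior. We can therefore cut both metrics off to $g_E$ inside $|y|=3/2$ and regard them as invariant metrics on $\R^4$ that agree for $|y|\leq5/2$.

Pass to global harmonic coordinates for each metric, as above. This does not change $E$. Call the resulting metrics $\hat g_1,\hat g_2$, and let $N=\sup r^{3/2}|\hat g_1-\hat g_2|_{2,\alpha}$. On $B=\{|y|\leq9/4\}$ we have $\hat g_1=\Psi^*\hat g_2$, where $\Psi$ is equivariant and close to the identity. In particular $\Psi(0)=0$. After rotating the second coordinates, $d\Psi(0)$ is symmetric and positive, and so $|d\Psi(0)-\mathrm{id}|\leq CN$.

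The transformation rule for the Christoffel symbols now gives $\|\Psi-\mathrm{id}\|_{C^{3,\alpha}(B)}\leq CN$. Thus $|\Ric_{\hat g_1}-\Ric_{\hat g_2}|_{0,\alpha}$ is at most $C\delta_1N$ on $B$. Outside $B$ it is at most $Cmr^{-7/2}$. Subtracting the equations \eqref{eq.reduced} for the two metrics gives $N\leq C\delta_1N+Cm$, so $N\leq Cm$.

Interpolate $\Psi$ to the identity in $2\leq|y|\leq9/4$, and let $g_3$ be the pull-back of $\hat g_2$ by the resulting diffeomorphism. Then $g_3=\hat g_1$ for $|y|\leq2$, and $|g_3-\hat g_1|_2\leq Cmr^{-3/2}$. Along the segment between these two metrics we have $|\Ric|\leq Cmr^{-7/2}$ for $|y|\geq2$. The claim follows from \eqref{eq.variation}.
\end{proof}

\section{The Size of a Bubble}\label{sec.size}

Let $D$ be the constant of Lemma~\ref{lemma.static}. The point of the next theorem is that $D$ does not depend on $K$.

\begin{theorem}[Bubbles Keep Their Size]\label{thm.size}
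For every $K>1$ there is $\delta'>0$ such that the following holds. If $(x,0)$ is $\delta'$-conical with radius $1$, then the inner radius of the neck through its annulus satisfies $\sup\lambda\leq D\inf\lambda$ on $[-K,-1/K]$.
\end{theorem}

We argue by induction on $|\Gamma|$. For the rest of the section we fix $\Gamma$ and assume the theorem for all non-trivial groups of smaller order. For $|\Gamma|=2$ this assumption is empty.

A \emph{conical sequence} is a sequence of flows with $\delta_i$-conical points $(x_i,0)$ of radius $1$ and group $\Gamma$, where $\delta_i\to0$. Its inner radii $\lambda_i$ tend to zero uniformly on bounded time intervals. We first study such sequences under the extra hypothesis that, on some bounded open interval $I\subset(-\infty,0)$,
\begin{equation}\label{eq.ratio}
\limsup_{i\to\infty}\ \frac{\sup_I\lambda_i}{\inf_I\lambda_i}<\infty.
\end{equation}

\begin{lemma}[Bubble trees]\label{lemma.trees}
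Take a conical sequence satisfying \eqref{eq.ratio}, and rescale it so that $\sup_I\lambda_i=1/100$. Consider times $t$ that come from a fixed compact subinterval of $I$. For fixed $s\geq1$ and large $i$, the fibre $\{r=s\}$ bounds a compact domain $\Omega_t(s)$ on its inner side, and
\[
e(t):=\int_{\Omega_t(4)}|\Ric|^2\,dV\to0\qquad\text{uniformly in }t.
\]
For any such times $t_i$, a subsequence of $\Omega_{t_i}(4)$ decomposes along a finite tree as follows. At the scale $a_v$ of each vertex, the flows converge for all times to a static Ricci-flat ALE orbifold $V_v$. Each edge is the slice at time $t_i$ of a neck over $[Ca_c,ca_p]\times[t_i-c^2a_p^2,t_i]$. In particular, the volume of $\Omega_t(4)$ is bounded.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence of any sequence of times $t_i$. By Lemma~\ref{lemma.ricciflat} and Theorem~\ref{thm.bamler}~i), the flows near time $t_i$ converge to a static orbifold. This is the root. By \eqref{eq.ratio} and Lemma~\ref{lemma.static}, it is ALE and has finitely many orbifold points, with groups of order less than $|\Gamma|$.

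Let $b$ be small and fixed. At distance $b$ from an orbifold point, the approximating flows are $\delta'$-conical at time $t_i+3b^2$, where $\delta'$ is as small as we wish. By the induction hypothesis, the inner radius of the corresponding neck is comparable to a single number $a_i\to0$ throughout $[t_i-2b^2,t_i+2b^2]$. We can therefore repeat the argument at scale $a_i$ and obtain a child. The orders of the groups decrease, so this process ends after finitely many steps.

The pieces form a compact manifold whose boundary is the fibre $\{r=4\}$, together with a local isometry into $M_i$. Points near the boundary have a single preimage, because the curvature scale is small on all pieces except the root. By a degree argument the map is an embedding.

Finally, $\int|\Ric|^2$ is scale-invariant, and it tends to zero on compact parts of the vertices. By Lemma~\ref{lemma.decay}~i), the remaining parts of the edges contribute arbitrarily little.
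\end{proof}

\begin{proposition}\label{prop.bounded}
If a conical sequence satisfies \eqref{eq.ratio} and $J\subset I$ is a compact interval, then $\sup_J\lambda_i\leq D\inf_J\lambda_i$ for large $i$.
\end{proposition}

\begin{proof}
Choose a compact interval $J'\subset I$ containing $J$ in its interior. We rescale as in Lemma~\ref{lemma.trees} and keep the names of the intervals, whose lengths now tend to infinity. Put $\sigma(t)=\frac18\operatorname{dist}(t,\partial J')$. The main claim is that
\begin{equation}\label{eq.claim}
\max_{t\in J'}\ \sigma(t)\int_{t-\sigma(t)}^{t+\sigma(t)}e\ \longrightarrow\ 0.
\end{equation}
Suppose that this fails along a subsequence. Translate a maximum point to $t=0$, and write $\sigma=\sigma(0)$ and $Q=\int_{-\sigma}^\sigma e$. Then
\begin{equation}\label{eq.Q}
\sigma Q\geq c>0,\qquad\int_{-4\sigma}^{4\sigma}e\leq16Q.
\end{equation}
Since $e\to0$ uniformly, we have $\sigma\to\infty$.

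\emph{Step 1: The outer neck.} Put $b=\sqrt\sigma$ and consider the neck over $[1,b]\times[-4\sigma,4\sigma]$. Along any sequence of its points with $r\to\infty$ we have $r^2|\Rm|_{50}\to0$. This follows from Lemma~\ref{lemma.decay}~i) if $r\to0$ in the original scale, and from $\delta_i\to0$ otherwise. Where $r$ stays bounded, $|\Ric|_1\to0$ by Lemma~\ref{lemma.trees}. Hence there are positive numbers $\eps_i\to0$ such that $r^2|\Ric|_1\leq\eps_i$ on the whole neck, and $r^2|\Rm|_{50}\leq\eps_i$ for $r\geq10^{-3}b$. Define the weight
\[
F=\big(e\,1_{[-4\sigma,4\sigma]}\big)^*+\sqrt{\eps_i}/\sigma.
\]
Then $F\to0$ uniformly, and \eqref{eq.Q} gives
\begin{equation}\label{eq.F}
\int_{-4\sigma}^{4\sigma}F^2\leq CQ.
\end{equation}
Let $|t|\leq3\sigma$, and let $x\in\Omega_t(2)$ have a backward parabolic ball of radius $\varrho\leq1$ on which $|\Rm|\leq\varrho^{-2}$. The interior estimates give
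\begin{equation}\label{eq.local}
\varrho^{2+k}|\nabla^k\Ric|(x,t)\leq C_kF(t).
\end{equation}
So Lemma~\ref{lemma.decay}~ii) applies with $G=\eps_i$. For $|t|\leq2\sigma$ and $2\leq r\leq b/2$ it yields
\begin{equation}\label{eq.outer}
|\Ric|\leq C\big(Fr^{-7/2}+\eps_i/\sigma\big),\qquad r|\nabla\Ric|_{50}\leq C\big(Fr^{-7/2}+w\,\eps_i/\sigma\big),
\end{equation}
where $w=r^{-1/2}+(r/b)^{1/2}$. Note that $\eps_i/\sigma=o(F)$.

\emph{Step 2: The tree.} Take any times $|t_i|\leq\frac32\sigma$ and pass to the tree of Lemma~\ref{lemma.trees}. On each edge, \eqref{eq.local} allows us to use Lemma~\ref{lemma.decay}~ii) with both weights equal to $CF$. At time $t_i$ this gives
\begin{equation}\label{eq.edge}
r^2|\Ric|_{10}\leq CF(t_i)\big((a_c/r)^{3/2}+(r/a_p)^2\big).
\end{equation}
We claim that for each fixed $s$, uniformly for $|t|\leq\frac32\sigma$,
\begin{equation}\label{eq.scalar}
\int_{\Omega_t(s)}\Sc^2\,dV=o\big(F(t)^2\big).
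\end{equation}
By \eqref{eq.edge}, it suffices to check this at the times $t_i$ on compact subsets of the regular part of each vertex.

Rescale the vertex $V$ to unit size and translate $t_i$ to $0$. By \eqref{eq.local}, \eqref{eq.outer} and the weight property, $\Ric/F(t_i)$ is locally bounded in $L^1$, and hence with all derivatives, on the regular part for $t\leq0$. Since $\Box\Sc=2|\Ric|^2$ and $F(t_i)\to0$, the functions $\Sc/F(t_i)$ subconverge to an ancient solution $f$ of the heat equation. By scale invariance, and by \eqref{eq.outer} in the case of the root,
\[
\int_{-h}^0\|f(t)\|_{L^2(V)}\,dt\leq Ch\qquad\text{for all }h>0.
\]
Logarithmic cut-offs around a point of $\R^4$ tend to zero in $W^{2,2}$, so $f$ also solves the heat equation across the orbifold points. As $V$ is Ricci-flat with Euclidean volume growth, the mean value inequality gives $|f(\cdot,0)|\leq C/h$ for all $h$. This proves \eqref{eq.scalar}.

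\emph{Step 3: Attaching ends.} Fix a large number $A$, and set $m(t)=C_2A^{-3/2}F(t)$, where $C_2$ is large and independent of $A$. For $|t|\leq\frac32\sigma$ and large $i$, we apply Lemma~\ref{lemma.exist} to $A^{-2}g(t)$ in the coordinates of Lemma~\ref{lemma.chart}, with
\[
m=m(t),\qquad\rho=\min\big\{b/(10A),\ (\delta_1/m)^{1/2}\big\}.
\]
The Ricci hypotheses follow from \eqref{eq.outer}. The first bound on $h$ follows from Lemma~\ref{lemma.decay}~i) and $\delta\ll\delta_1$, and so does the last one if $m\rho^2=\delta_1$. If instead $\rho=b/(10A)$, then $|h|_{40}\leq C\eps_i$ for $|y|\geq\rho/2$, while $m\rho^2\geq c(A)\sqrt{\eps_i}$.

Scaling back, we obtain an ALE metric $\tilde g_t$ that agrees with $g(t)$ on $\Omega_t(5A)$. We choose one for each $t$, with no regularity in $t$, and put $\mathcal E(t)=E(\tilde g_t)$.

Along any sequence of times $t_i$, the attached ends subconverge to a Ricci-flat end. Together with the interior of the root, this end forms a new root. Lemmas~\ref{lemma.chart} and~\ref{lemma.decay}~i) provide coordinates on the edges, which subconverge to end coordinates of the vertices. By \eqref{eq.end}, \eqref{eq.local}, \eqref{eq.outer} and \eqref{eq.edge}, Theorem~\ref{thm.tree} applies with $m_i=F(t_i)$. Therefore
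\begin{equation}\label{eq.small}
\mathcal E(t)=o\big(F(t)\big)\qquad\text{uniformly for }|t|\leq\tfrac32\sigma.
\end{equation}

\emph{Step 4: Almost monotonicity.} Let $t\leq t'\leq t+2A^2$. Let $\chi$ be a time-independent cut-off equal to $1$ on $\Omega_t(4A)$ and supported in $\Omega_t(5A)$. Consider the path of ALE metrics
\[
\tilde g_t+\chi\,(g(s)-g(t)),\qquad s\in[t,t'].
\]
We work for a moment in units of length $A$. By \eqref{eq.outer} and the weight property, the time integral of $|\Ric|_{30}$ on the collar $\{1/2\leq r\leq6\}$ is at most $Cm(t)$. Hence all metrics on the path satisfy \eqref{eq.end} with $m=Cm(t)$, and the region $\{0<\chi<1\}$ contributes $O(m(t)^2)$ to the integral of \eqref{eq.variation} along the path. By Lemma~\ref{lemma.unique}, the value of $E$ at the end of the path differs from $E(\tilde g_{t'})$ by $O(m(t)^2+m(t')^2)$. Scaling back, we obtain
\begin{equation}\label{eq.monotone}
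\mathcal E(t')-\mathcal E(t)\geq\int_t^{t'}\Big(2e(s)-\int_{\Omega_s(5A)}\Sc^2dV\Big)ds-CA^{-1}\big(F(t)^2+F(t')^2\big),
\end{equation}
with $C$ independent of $A$.

Divide the time axis into intervals of length $A^2$, and pick in each a time at which $F^2$ is at most its average. By \eqref{eq.F}, there are picked times $t_-\in[-\frac32\sigma,-\sigma]$ and $t_+\in[\sigma,\frac32\sigma]$ with $F(t_\pm)^2\leq CQ/\sigma$. We sum \eqref{eq.monotone} over consecutive picked times from $t_-$ to $t_+$. By \eqref{eq.F} and \eqref{eq.scalar},
\[
\mathcal E(t_+)-\mathcal E(t_-)\geq\big(2-o(1)-CA^{-3}\big)Q\geq Q,
\]
provided that $A$ was chosen large. On the other hand, \eqref{eq.small} bounds the left-hand side by $o(\sqrt{Q/\sigma})$. Thus $\sigma Q\to0$. This contradicts \eqref{eq.Q} and proves \eqref{eq.claim}.

\emph{Step 5: Conclusion.} By \eqref{eq.claim} and Cauchy--Schwarz, the integral of $\sqrt e$ over the unit neighbourhood of $J$ tends to zero. Let $\Lambda=\sup_J\lambda_i$, which is bounded away from zero. By the interior estimates,
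\[
\int_J\ \sup_{\Lambda<r\leq10\Lambda}|\Ric|_{10}\,dt\to0.
\]
Pick $t_1\in J$ with $\lambda_1:=\lambda_i(t_1)\geq\Lambda/2$, and let $U\subset M_i$ be the annulus $\{3\lambda_1\leq r\leq9\lambda_1\}$ at time $t_1$. As long as $U$ stays in $\{\Lambda<r\leq10\Lambda\}$, its metric changes by $o(1)$ in $C^{10}$, and hence $r$ changes on $U$ by at most one percent. By continuity, this holds throughout $J$.

By \eqref{eq.lower}, at every time in $J$ there is therefore a point of $U$ with $r\geq\frac32\Lambda$ and $r^2|\Rm|\geq\frac34\eps_1$. For large $i$, \eqref{eq.upper} rules this out at any time with $\lambda_i<\Lambda/D$.
\end{proof}

It remains to remove hypothesis \eqref{eq.ratio}. For a neck with outer radius $1$ over the time interval $[-4K,0]$, and for $t\in[-3K,0)$, define
\[
\ell(t)=\sup\big\{l\in[0,\min\{1,|t|\}]\ \big|\ \sup\lambda\leq D\inf\lambda\text{ on }[t-l,t+l]\big\}.
\]
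The function $\ell$ is $1$-Lipschitz. Given $L$, we call a time $t$ \emph{fast} if $\ell(t)\leq L\lambda(t)^2$.

\begin{lemma}[Descent]\label{lemma.descent}
For every $\eta\in(0,1)$ there is $L\geq1$ with the following property. Let $s\in[-\frac52K,0)$ satisfy $L\ell(s)\leq\min\{1,|s|\}$. Suppose that no time $t$ with $|t-s|\leq L^{1/2}\ell(s)$ and $\lambda(t)\geq\lambda(s)$ is fast. Then there is a time $s'$ with
\[
|s'-s|\leq\ell(s),\qquad\lambda(s')\geq\lambda(s)/D,\qquad\ell(s')\leq\eta\,\ell(s).
\]
\end{lemma}

\begin{proof}
Take counterexamples with $L\to\infty$, and rescale so that $\ell(s)=1$. The outer radius is now at least $L^{1/2}$, and $\lambda(s)\leq L^{-1/2}$.

Let $|t-s|\leq L^{1/2}$. If $\lambda(t)>D\lambda(s)$, then $L\lambda(t)^2<\ell(t)\leq|t-s|$. In every case, therefore, $\lambda(t)\leq DL^{-1/4}$. By Lemmas~\ref{lemma.decay}~i) and~\ref{lemma.chart}, the flows form a conical sequence with time origin $s+3$.

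As the conclusion fails, $\ell\geq\eta$ on $(s-1,s+1)$, and by continuity also at $s\pm1$. Hence $\sup\lambda\leq D^3\inf\lambda$ on $\{|t-s|<1+\eta\}$. Proposition~\ref{prop.bounded} now gives $\ell(s)\geq1+\eta/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.size}]
It suffices to prove the estimate far along any conical sequence. Let $N$ be a large constant, to be fixed below, and take $L$ from Lemma~\ref{lemma.descent} for $\eta=D^{-N}$.

We claim that for large $i$ there are no fast times in $[-2K,-1/(2K)]$. Suppose otherwise, and choose $K_i\to\infty$ with $K_i\sup\lambda_i^2\to0$. Starting from a fast time $t$, move to another fast time within distance $K_i\lambda(t)^2$ at which $\lambda$ is more than twice as large, for as long as this is possible. The process stops, and the total displacement tends to zero. Translate the final time to $0$ and rescale so that $\lambda(0)=1$. Then $0$ is fast, and no time in $[-K_i,K_i]$ with $\lambda>2$ is fast.

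Let $s$ lie in a fixed bounded interval, let $i$ be large, and suppose that $\lambda(s)>D^{k+1}$ for an integer $k\geq0$. Then $\ell(s)\leq|s|$, and we can apply Lemma~\ref{lemma.descent} $k$ times. We arrive at a time with $\lambda>D$. This time is not fast, so $\ell\geq1$ there. It follows that $|s|\geq D^{kN}$. We have shown that
\begin{equation}\label{eq.growth}
\lambda(s)\leq D^2(1+|s|)^{1/N}
\end{equation}
on every bounded interval, for large $i$.

For large $j$, the sets $P_j=\{2^j\leq r\leq2^{j+1},\ 4^j\leq t\leq2\cdot4^j\}$ therefore lie well inside the neck once $i$ is large. By \eqref{eq.growth}, we can apply Lemma~\ref{lemma.ricciflat} with inner radius $2^{j-2}$ on a time interval of length $c2^{jN}$. This gives $\sup_{P_j}|\Ric|\leq C_N2^{-j(N-2)/64}$.

The function $\Sc+o(1)$ is a non-negative supersolution of the heat equation. By the weak Harnack inequality, its average over $P_j$ is at most $C_H$ times its infimum over $P_{j+1}$, where $C_H$ does not depend on $N$. Fix $N$ with $2^{(N-2)/64}>C_H$. Chaining these inequalities, and letting first $i$ and then the length of the chain tend to infinity, we find that the average of $\Sc$ over each such $P_j$ tends to zero.

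By Theorem~\ref{thm.bamler}~i), the flows subconverge to a single static orbifold for all times. Since $\lambda$ is bounded on $[-2L,2L]$ and $\lambda(0)=1$, the estimates \eqref{eq.upper} and \eqref{eq.lower} give $\sup\lambda\leq D\inf\lambda$ on this interval for large $i$. So $0$ is not fast, and this contradiction proves the claim.

We return to the original scale and let $I=(-\frac32K,-\frac3{4K})$. If $\ell(s)<(100KL)^{-1}$ for some $s\in I$, then Lemma~\ref{lemma.descent} can be applied indefinitely without leaving $[-2K,-1/(2K)]$. This produces times with $\ell\to0$ in a single flow, although $\ell>L\inf\lambda_i^2>0$ on that interval. Hence $\ell\geq(100KL)^{-1}$ on $I$, which implies \eqref{eq.ratio}. Proposition~\ref{prop.bounded} completes the induction.
\end{proof}

\section{Tangent Flows at Singular Points}\label{sec.proofs}

Let $\mu$ be a conjugate heat kernel based at the singular time $T$, and set
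\[
\Phi(\tau)=\int_M\min\{1,\tau|\Sc|\}\,d\mu_{T-\tau}.
\]
This function is continuous. If the scales $\tau_j\to0$ define a tangent flow, then by self-similarity $\Phi(s\tau_j)$ converges to a constant, locally uniformly in $s>0$. The constant is zero exactly when the tangent flow is $\R^4/\Gamma$, with $\Gamma$ possibly trivial.

We say that $(g,\mu)$ is \emph{$\eps$-close to $\R^4/\Gamma$ at scale $\tau$} if the following holds after translating $T$ to $0$ and rescaling $\tau$ to $1$. There is a chart on $\{\eps<|y|<\eps^{-1}\}/\Gamma$, or on the whole ball if $\Gamma=1$, in which $g$ is $\eps$-close to $g_E$ in $C^{[1/\eps]}$ for $t\in[-\eps^{-2},0)$. Moreover, $\mu_t$ is $\eps$-close in total variation to the Gaussian measure for $t\in[-\eps^{-1},-\eps]$. For small $\eps$, the charts at comparable scales overlap, since each carries most of $\mu$. In particular, they have the same group.

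\begin{proposition}[Gap for $\Phi$]\label{prop.gap}
For every small $\eps>0$ there is $\gamma=\gamma(\eps,Y)>0$ such that the following holds. For each $\mu$ there is $\tau_0>0$ such that $(g,\mu)$ is $\eps$-close to $\R^4$ at every scale $\tau\leq\tau_0$ with $\Phi(\tau)\leq\gamma$.
\end{proposition}

\begin{proof}
The Nash entropy of $\mu$ is monotone and bounded, so it converges as $\tau\to0$. By Theorem~\ref{thm.bamler}~ii) and a contradiction argument, there is $\gamma(\eps,Y)$ with the following property. If $\tau$ is small, depending on $\mu$, and $\Phi(\tau)\leq2\gamma$, then $(g,\mu)$ is $\eps$-close to some $\R^4/\Gamma$ at scale $\tau$. Suppose that $\Phi(\tau_j)\leq\gamma$ and $\Gamma\neq1$ along a sequence $\tau_j\to0$.

On an interval of small scales that contains $\tau_j$ and on which $\Phi\leq2\gamma$, the annuli form a single neck. Put $\hat\lambda(\tau)=\lambda(T-\tau)/\sqrt\tau\in(0,1]$. For small $\eps$, Theorem~\ref{thm.size} applies with $K=8D^2$ and time origin just before $T$. It gives
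\begin{equation}\label{eq.double}
\hat\lambda(\tau)\geq2\hat\lambda(4D^2\tau)
\end{equation}
whenever both scales lie in the interval.

We first show that $\Phi(\tau_j)\to0$. Pass to a subsequence that defines a tangent flow. For every $S>1$ we then have $\Phi\leq2\gamma$ on $[\tau_j/S,S\tau_j]$ for large $j$. Iterating \eqref{eq.double} shows that $\hat\lambda\to0$ uniformly on $[\tau_j,S\tau_j]$. So there is a neck over $[o(\sqrt{\tau_j}),\sqrt{S\tau_j}]\times[T-S\tau_j,T-\tau_j]$. At time $T-\tau_j$, Lemma~\ref{lemma.decay}~i) gives
\[
\tau_j|\Rm|\leq CS^{-1/4}+o(1)\qquad\text{for }\sqrt{\tau_j}\leq r\leq2\sqrt{\tau_j}.
\]
As $S$ is arbitrary, the tangent flow is flat on an open set. It is therefore a flat cone, and $\Phi(\tau_j)\to0$.

Next, suppose that for all large $j$ there is a largest $\tau_j'<\tau_j$ with $\Phi(\tau'_j)=\gamma$. By continuity, the group at scale $\tau_j'$ is still non-trivial. The previous paragraph, applied to $\tau_j'$, gives $\Phi(\tau_j')\to0$, which is absurd. Hence $\Phi<\gamma$ on $(0,\tau_j]$ for some large $j$. But then \eqref{eq.double} forces $\hat\lambda$ to be unbounded, a contradiction.
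\end{proof}

\begin{proof}[Proof of Theorem~\ref{conethm}]
Suppose that the scales $\tau_j$ define a tangent flow $\R^4/\Gamma$. Then $\Phi(\tau_j)\to0$, so $\Gamma=1$ by Proposition~\ref{prop.gap}. The claim follows from Theorem~\ref{thm.bamler}~ii).
\end{proof}

To pass from tangent flows to a fixed point of $M$, we use an elementary observation. Let $\chi$ be a time-independent, compactly supported function with $|\Delta\chi|\leq C$ on $M\times[s,T)$. Then
\begin{equation}\label{eq.trap}
\Big|\chi(p)-\int\chi\,d\nu_{p,t;s}\Big|\leq C(T-s)\qquad\text{for all }t\in(s,T).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose that there are flows $g_i$ on $[0,T_i)$ satisfying \eqref{eq.entropy}, with singular points $p_i$ such that $\liminf_{t\nearrow T_i}(T_i-t)\Sc(p_i,t)<1/i$. Choose times $t_i=T_i-\tau_i$ with $\tau_i\Sc(p_i,t_i)<1/i$ and $i\tau_i<T_i$.

The Nash entropy at $(p_i,t_i)$ is monotone with values in $[-Y,0]$. Hence there are scales $\sigma_i\in[i^{1/4}\tau_i,i^{1/2}\tau_i]$ around which it is asymptotically constant. Rescale so that $\sigma_i=1$ and $T_i=0$. Then $t_i\to0$ and $\Sc(p_i,t_i)\to0$. Both parts of Theorem~\ref{thm.bamler} apply, so $(g_i,\nu_{p_i,t_i})$ subconverges to some $\R^4/\Gamma$. On compact subsets of the regular part, the convergence is uniform up to time $0$.

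The hypersurface $\{|y|=1\}$ bounds a compact domain $\Omega_i$. This is clear if $\Gamma=1$. If $\Gamma\neq1$, it follows from Theorem~\ref{thm.size} and Lemma~\ref{lemma.trees}. These results also show that, at any fixed negative time, the part of $\Omega_i$ inside $\{|y|=\beta\}$ has volume at most $C\beta^4+o(1)$.

Let $0\leq\chi\leq1$ be supported in the interior of $\Omega_i$ and equal to $1$ inside $\{|y|=1/2\}$. Then $|\Delta\chi|\leq C$ for $t\in[-1,0)$. Fix $\kappa>0$ so small that $C\kappa\leq0.1$ and $\int\chi\,d\nu_{p_i,t_i;-\kappa}\geq0.9$ for large $i$. By \eqref{eq.trap},
\begin{equation}\label{eq.mass}
\chi(p_i)\geq0.8,\qquad\nu_{p_i,t;s}(\Omega_i)\geq0.7\quad\text{for all }-\kappa\leq s<t<0.
\end{equation}
If $\Gamma=1$, then $p_i$ lies in a ball on which the curvature is bounded up to the final time, so $p_i$ is not singular. Hence $\Gamma\neq1$. By \eqref{eq.mass} and the variance bound, the measures $\nu_{p_i,t;s}$ are tight as $t\nearrow0$. They therefore subconverge to a conjugate heat kernel $\mu^i$ based at the singular time.

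Now fix these kernels $\mu^i$ and a small $\eps$, and repeat the argument with times $t_i$ closer to $T_i$. We choose them so that $i\tau_i\leq\tau_0(\mu^i)$, with $\tau_0$ from Proposition~\ref{prop.gap}, and so that the Nash entropy of $\mu^i$ varies by less than $1/i$ on $(0,i\tau_i]$. At scale $\sigma_i$, the pairs $(g_i,\mu^i)$ then subconverge to a shrinker.

By \eqref{eq.mass} and the density bound, $\mu^i_{-\kappa}(\{\beta\leq|y|\leq1\})\geq1/2$ for a small fixed $\beta$ and large $i$. So the shrinker contains a flat annulus with non-trivial group, and it must be a non-trivial flat cone. In particular $\Phi(\sigma_i)\to0$, while $(g_i,\mu^i)$ is not $\eps$-close to $\R^4$ at scale $\sigma_i$. This contradicts Proposition~\ref{prop.gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
The description of $\Sigma$ in i) is immediate from Theorem~\ref{mainthm}. Since $dV_{g(t)}=\exp(-\int_0^t\Sc)\,dV_{g(0)}$ and $\Sc$ is bounded below, dominated convergence gives $\Vol_{g(t)}(\Sigma)\to0$.

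For ii), take $p\in\Sigma$ and let $\mu$ be a limit of $\nu_{p,t}$ along a sequence $t\nearrow T$. If $(g,\mu)$ were $\eps$-close to $\R^4$ at some scale, for a small universal $\eps$, then \eqref{eq.trap} would show as above that $p$ is not singular. By Proposition~\ref{prop.gap}, we therefore have $\Phi(\tau)>\gamma$ for all small $\tau$. As $\Sc$ is bounded below, the set $\{\tau\Sc\geq\gamma/2\}$ then has $\mu_{T-\tau}$-measure at least $\gamma/2$. By the density bound, its volume is at least $c\tau^2$. It follows that $\int_M|\Sc|^q\,dV_{g(T-\tau)}\geq c_q\tau^{2-q}$, which gives the remaining claims.
\end{proof}

\end{document}
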